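\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath}

\title{Divergence of the effective conductivity of\\
random superconducting networks at the percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\e{\varepsilon}
\def\ZZ{\mathbb{Z}}
\def\rr{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\CC{\mathcal{C}}
\def\DD{\mathcal{D}}
\def\RR{\mathcal{R}}
\def\lr{\leftrightarrow}

\begin{document}
\maketitle

\noindent
{\bf Abstract.}
We study the effective conductivity of a resistor network on $\ZZ^d$ whose edges are independently replaced by perfect conductors with probability $p$. For $2\le d\le 5$ we prove that it diverges as $p$ increases to the percolation threshold $p_c$. For $d\ge 11$ we prove that it is of exact order $\log(1/(p_c-p))$, so that the superconductivity exponent has its predicted mean-field value $s=0$.

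\bigskip

\section{Introduction}
This paper deals with the critical behaviour of a standard model for mixtures of a normal conductor and a superconductor, or of a dielectric and a metal. Each edge of $\ZZ^d$ is independently `open' with probability $p$. Open edges have conductance $a_e=h\ge1$, the others have conductance $a_e=1$, and the energy of a potential $\varphi$ is
\begin{equation}\label{energy}
\sum_{e=\{x,y\}}a_e\,(\varphi(y)-\varphi(x))^2 .
\end{equation}
On large scales the network behaves as a homogeneous medium with a deterministic conductivity $\sigma(p,h)$, given by a cell formula (see \cite{Ku,JKO}). Perfect conductors are described by
$$
\sigma(p)=\lim_{h\to+\infty}\sigma(p,h),
$$
which corresponds to requiring that $\varphi$ be constant on each open cluster.

A simple admissible potential is obtained by evaluating a linear function at the barycenter of each cluster. If $\Delta$ is the diameter of the cluster of the origin, this gives
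\begin{equation}\label{bary}
\sigma(p)\le C\bigl(1+\EE_p[\Delta^2]\bigr),
\end{equation}
so that $\sigma(p)$ is finite below the percolation threshold $p_c$. It has been predicted since the 1970s that $\sigma(p)$ diverges as $(p_c-p)^{-s}$ \cite{ES,BI,Str}, where the {\em superconductivity exponent} $s$ is positive for $d<6$ and vanishes in high dimension \cite{Str,Ste}. A proof requires a bound from below, and the presence of large clusters does not by itself provide one. Indeed, if $d\ge3$ a long cluster may have a small capacity, in which case a potential can be made constant on it at a negligible cost.

Most rigorous results concern the opposite problem, in which a conductor is mixed with an insulator \cite{Ke,GK,CC}. In the plane the two problems are dual, and this yields the divergence of $\sigma$ for $d=2$. For perfectly conducting or rigid inclusions in higher dimension, sufficient conditions for the finiteness of the effective coefficients are given in \cite{JKO,GG,DG}, and \eqref{bary} is an elementary condition of that type. We know of no earlier proof that $\sigma(p)$ diverges at $p_c$ in any dimension $d\ge3$.

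Our first result is a Divergence Theorem, which covers the physical dimension: if $2\le d\le5$ then
\begin{equation}\label{div-intro}
\lim_{p\uparrow p_c}\sigma(p)=+\infty,\qquad \lim_{h\to+\infty}\sigma(p_c,h)=+\infty .
\end{equation}
No scaling hypothesis on critical percolation is made. The proof is by contradiction. If $\sigma$ stays bounded then a corrector exists at $p_c$, and a trace inequality for this corrector bounds first the volume of critical clusters and then the two-point function. Below dimension six these bounds are incompatible with criticality. The main probabilistic tool here is the tightness theorem of Hutchcroft \cite{Hu} for the largest cluster.

Our second result gives the exact order of $\sigma$ in high dimension, jointly in the two parameters: if $d\ge11$ then
\begin{equation}\label{log-intro}
c\log L\le\sigma(p,h)\le C\log L,\qquad L=2+\min\Bigl\{h,{1\over p_c-p}\Bigr\},
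\end{equation}
for all $p\le p_c$ and $1\le h\le+\infty$. Hence $s=0$, although the conductivity still diverges.

The upper bound in \eqref{log-intro} follows from a truncated form of \eqref{bary} and the one-arm estimate of Kozma and Nachmias \cite{KN}. For the lower bound we test the energy with a polarization field, as in the method of Hashin and Shtrikman \cite{HS}. The field is a sum of dipoles whose two ends lie in the same cluster. Each dyadic length contributes a mean dipole moment of order one, and the charges corresponding to different lengths are almost orthogonal in $H^{-1}$.

We note that our argument for \eqref{div-intro} gives no rate, and that the dimensions $6\le d\le10$ are not covered. For $7\le d\le10$ we do obtain \eqref{log-intro} conditionally on the expected decay \eqref{two-point} of the critical two-point function.

\section{Setting of the problem}
Let $d\ge2$, and let $U_e$ be independent uniform random variables in $[0,1]$, indexed by the nearest-neighbour edges of $\ZZ^d$. An edge is {\em $p$-open} if $U_e\le p$. Given $1\le h<+\infty$, we set $a_e=h$ on $p$-open edges and $a_e=1$ on the others. We write $a_i$ for the conductance of $\{0,e_i\}$.

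If $u$ is a function of $(U_e)$ then $u(x)$ denotes the same function evaluated at $(U_{e+x})$, and $D_iu=u(e_i)-u$. We define
\begin{equation}\label{cell}
F_{p,h}(u)=\EE\sum_{i=1}^d a_i(\delta_{1i}+D_iu)^2,\qquad
\sigma(p,h)=\inf_{u\in L^2(\PP)}F_{p,h}(u),
\end{equation}
and $\sigma(p)=\sigma(p,+\infty)=\sup_h\sigma(p,h)$. These quantities are non-decreasing in $p$ and $h$, and by symmetry the first coordinate direction may be replaced by any other. Since $a_i\ge1$ and $\EE D_iu=0$, we have
\begin{equation}\label{coercive}
F_{p,h}(u)\ge 1+\EE\sum_i(D_iu)^2 .
\end{equation}

\subsection{Notation}
The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $d$ and, in Section \ref{sec-div}, on an exponent $\delta$.

$|x|$ is the maximum norm of $x\in\rr^d$, $\#A$ is the cardinality of $A$, and $\rho(A)=\sum_{x\in A}\rho(x)$.

$\Lambda_r=[-r,r]^d\cap\ZZ^d$ and $Q_r=[0,r)^d\cap\ZZ^d$. A {\em cube of side $r$} is a translate of $Q_r$.

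A {\em scale} is one of the numbers $1,2,4,\ldots$ The letters $r$ and $R$ always denote scales. If a cube of side $R\ge r$ is given then $\DD_r$ is its partition into cubes of side $r$.

Connections and clusters refer to $p_c$-open edges, except under the symbols $\PP_p$ and $\EE_p$. We write $x\lr y$ if $x$ and $y$ are joined by an open path, $\CC(x)$ for the cluster of $x$, and $\Delta$ for the diameter of $\CC(0)$. Finally,
$$
\tau(x)=\PP(0\lr x),\qquad T(R)=\sum_{x\in\Lambda_R}\tau(x).
$$

\subsection{Preliminaries on percolation}

\subsubsection{Estimates valid in every dimension}
The {\em BK inequality} \cite{BK} states that the probability that two connections are realized by disjoint open paths is at most the product of their probabilities. It implies the {\em tree-graph inequalities} \cite{AN}: for every $A\subset\ZZ^d$,
\begin{equation}\label{tree}
\PP(x,y,y'\hbox{ are connected within }A)\le\sum_{z\in A}\tau(x-z)\tau(y-z)\tau(y'-z),
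\end{equation}
and moreover
\begin{equation}\label{third}
\EE_p\bigl[(\#\CC(0))^3\bigr]\le3\bigl(\EE_p[\#\CC(0)]\bigr)^5 .
\end{equation}

For $p<p_c$ the variable $\Delta$ has an exponential tail, while at $p_c$ we have
\begin{equation}\label{critical}
\sum_{|y|=n}\PP(0\lr y\hbox{ within }\Lambda_n)\ge{1\over2d}\qquad\hbox{for all integers }n\ge1
\end{equation}
(see \cite{DT} for both facts).

For a finite set $B$ let $K(B)=\max_x\#(\CC(x)\cap B)$, and let
$$
M(r)=\min\{n\in\mathbb N:\PP(K(Q_r)\ge n)\le e^{-1}\}.
$$
Since $M(r)\ge2$, minimality gives
\begin{equation}\label{median}
\PP\bigl(K(Q_r)\ge M(r)/2\bigr)\ge e^{-1}.
\end{equation}
The tightness theorem \cite[Theorem 2.2]{Hu} states that
\begin{equation}\label{tight}
\PP\bigl(K(Q_r)\ge\alpha M(r)\bigr)\le e^{-\alpha/9}\qquad\hbox{for all }\alpha\ge1 .
\end{equation}

\subsubsection{Estimates in high dimension}
In Section \ref{sec-log} we assume that
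\begin{equation}\label{two-point}
d\ge7\qquad\hbox{and}\qquad c(1+|x|)^{2-d}\le\tau(x)\le C(1+|x|)^{2-d}.
\end{equation}
This holds for all $d\ge11$ by \cite{Ha,FH}. It implies the one-arm estimate \cite{KN}
\begin{equation}\label{arm}
\PP(\Delta\ge\ell)\le C\ell^{-2}\qquad\hbox{for }\ell\ge1 .
\end{equation}
It also implies the triangle condition, and hence, by \cite{AN},
\begin{equation}\label{suscept}
\EE_p[\#\CC(0)]\le {C\over p_c-p}\qquad\hbox{for }p<p_c .
\end{equation}

For $\ell\ge1$ set $t_\ell(z)=\sum_{y\in\Lambda_\ell}\tau(y-z)$. By \eqref{two-point} we have $t_\ell(z)\le C\ell^2$ for all $z$, and $t_\ell(z)\le C\ell^d|z|^{2-d}$ for $|z|>2\ell$. Summing separately inside and outside $\Lambda_{2\ell}$ we get
\begin{equation}\label{conv}
\sum_z\tau(z)t_\ell(z)\le C\ell^4,\qquad \sum_z\tau(z)t_\ell(z)^2\le C\ell^6 .
\end{equation}
In particular, by \eqref{tree},
\begin{equation}\label{second}
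\EE\bigl[(\#(\CC(0)\cap\Lambda_\ell))^2\bigr]\le C\ell^6 .
\end{equation}

\subsubsection{A test function}
The following is the truncated form of \eqref{bary}.

\begin{lemma}\label{test}
For all $p$, all finite $h$ and all $\ell\ge1$ we have
$$
\sigma(p,h)\le C\bigl(1+\EE_p[\Delta^2;\Delta\le\ell]\bigr)+h\,\PP_p(\Delta>\ell).
$$
In particular \eqref{bary} holds, and $\sigma(p)<+\infty$ for $p<p_c$.
\end{lemma}

\begin{proof}
Let $u$ be the first coordinate of the barycenter of the $p$-open cluster of $0$ if its diameter is at most $\ell$, and let $u=0$ otherwise. Then $\EE u^2\le\EE_p[\Delta^2;\Delta\le\ell]$. If $\{0,e_i\}$ is $p$-open then $\delta_{1i}+D_iu$ equals $0$ when $\Delta\le\ell$, and equals $\delta_{1i}$ when $\Delta>\ell$. On the other edges we use $(\delta_{1i}+D_iu)^2\le3(1+u^2+u(e_i)^2)$. This gives the estimate, and \eqref{bary} follows by letting first $\ell$ and then $h$ tend to $+\infty$.
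\end{proof}

\section{A divergence theorem}\label{sec-div}
The result of this section shows that in low dimension the conductivity reaches the value $+\infty$ without a jump.

\begin{theorem}[divergence theorem]\label{t-div}
Let $2\le d\le5$. Then $\lim\limits_{p\uparrow p_c}\sigma(p)=+\infty$. Consequently $\sigma(p_c,h)\to+\infty$ as $h\to+\infty$, and $\sigma(p)$ is finite if and only if $p<p_c$.
\end{theorem}

The last two assertions follow from the first by monotonicity and Lemma \ref{test}. To prove the first one we will derive a contradiction from the assumption
\begin{equation}\label{bounded}
\sup_{p<p_c}\sigma(p)<+\infty .
\end{equation}
We begin with a dyadic version of the classical trace inequality for Sobolev functions.

\begin{lemma}\label{trace}
Let $Q$ be a cube of side $R$, let $\rho\ge0$ on $Q$, and let $\psi:Q\to\rr^d$ have average $\psi_Q$. Then
$$
\sum_{x\in Q}\rho(x)|\psi(x)-\psi_Q|\le C\|\nabla\psi\|_Q\sum_{r\le R}\Bigl(r^{2-d}\sum_{B\in\DD_r}\rho(B)^2\Bigr)^{1/2},
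$$
where $\|\nabla\psi\|_Q^2$ is the sum of $|\psi(x)-\psi(y)|^2$ over the edges $\{x,y\}$ contained in $Q$.
\end{lemma}

\begin{proof}
For $r<R$ and $B\in\DD_r$ let $B'\in\DD_{2r}$ be the cube containing $B$. By telescoping, the left-hand side is at most
$$
\sum_{r<R}\sum_{B\in\DD_r}\rho(B)|\psi_B-\psi_{B'}|.
$$
The Poincar\'e inequality in $B'$ gives $|\psi_B-\psi_{B'}|^2\le Cr^{2-d}\|\nabla\psi\|_{B'}^2$. Since each $B'$ occurs $2^d$ times, it remains to apply the Cauchy--Schwarz inequality to the inner sum.
\end{proof}

Assumption \eqref{bounded} is used only through the next proposition.

\begin{proposition}[estimate of connected pairs]\label{pairs}
Assume \eqref{bounded}. For every $\eta>0$ there exists $C_\eta$ with the following property. Let $Q$ be a cube of side $R$, and let $w\ge0$ be a bounded random function on $Q\times Q$ such that $w(x,y)=0$ unless $x\lr y$. Set $\rho(x)=\sum_y(w(x,y)+w(y,x))$. Then
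\begin{equation}\label{pairs-est}
\EE\sum_{x,y}w(x,y)|x-y|\le C_\eta\,\EE\rho(Q)+\eta R^{d/2}\sum_{r\le R}\Bigl(r^{2-d}\,\EE\sum_{B\in\DD_r}\rho(B)^2\Bigr)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $p_n\uparrow p_c$ with $p_n<p_c$. Taking almost minimizers for $\sigma(p_n,n)$ in each of the $d$ coordinate directions, we obtain $u_n\in L^2(\PP;\rr^d)$ such that $D_iu_n$ is bounded in $L^2$ and
$$
\lim_{n\to+\infty}\EE\bigl[|e_i+D_iu_n|^2;\ U_{\{0,e_i\}}\le p_n\bigr]=0\qquad\hbox{for all }i .
$$
Along a subsequence $D_iu_n$ converges weakly to some $G_i$. Then $e_i+G_i=0$ almost surely on $\{U_{\{0,e_i\}}\le p_m\}$ for every $m$, and hence on $\{U_{\{0,e_i\}}\le p_c\}$. The identities $D_iG_j=D_jG_i$ are preserved in the limit. Almost surely there is therefore $\Psi:\ZZ^d\to\rr^d$ with $\Psi(0)=0$ and $\Psi(x+e_i)-\Psi(x)=G_i(x)$, and the function $x+\Psi(x)$ is constant on each cluster.

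The fields $(D_iu)_i$ with $u$ bounded form a linear space. Its closure in $L^2$ is weakly closed and contains $(D_iu_n)_i$, so that it contains $(G_i)_i$. Given $\eta'>0$ we may then choose a bounded $u$ such that $\EE\sum_i|G_i-D_iu|^2\le(\eta')^2$. The function $\psi(x)=\Psi(x)-u(x)$ satisfies $\EE\|\nabla\psi\|_Q^2\le(\eta')^2R^d$. If $x\lr y$ then
$$
|x-y|=|\Psi(x)-\Psi(y)|\le2\|u\|_\infty+|\psi(x)-\psi_Q|+|\psi(y)-\psi_Q| .
$$
We multiply by $w(x,y)$, sum, and apply Lemma \ref{trace}. Taking expectations and using the Cauchy--Schwarz inequality we obtain \eqref{pairs-est} with $C_\eta=\|u\|_\infty$ and $\eta=C\eta'$.
\end{proof}

We first apply this estimate to the largest cluster in a cube.

\begin{proposition}[volume of clusters]\label{volume}
Assume \eqref{bounded}. Then for every $\delta>0$ we have $M(r)\le Cr^{d-2+\delta}$ for all scales $r$.
\end{proposition}

\begin{proof}
Otherwise the sequence $M(r)/r^{d-2+\delta}$ is unbounded, and there exist arbitrarily large $R$ such that
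\begin{equation}\label{record}
M(r)\le\Bigl({r\over R}\Bigr)^{d-2+\delta}M(R)\qquad\hbox{for all }r\le R .
\end{equation}
Let $Q=Q_R$, and fix $A\ge1$ such that $\sum_{i\ge0}2^{di}\exp(-A2^{i\delta/2}/9)\le1/(2e)$. Let $H$ be the event that $K(Q)\ge M(R)/2$ and
$$
K(B)\le A\Bigl({R\over r}\Bigr)^{\delta/2}M(r)\qquad\hbox{for all }r\le R\hbox{ and }B\in\DD_r .
$$
By \eqref{median}, \eqref{tight} and a union bound, $\PP(H)\ge1/(2e)$.

On $H$ choose by a fixed rule a cluster with $K(Q)$ points in $Q$, and let $\nu$ be the uniform probability on those points. By \eqref{record},
\begin{equation}\label{frostman}
\nu(B)\le2A\Bigl({r\over R}\Bigr)^{d-2+\delta/2}\qquad\hbox{for }B\in\DD_r .
\end{equation}
We take $w(x,y)=\nu(x)\nu(y)$ on $H$, so that $\rho=2\nu$, and $w=0$ outside $H$. Since $\sum_B\nu(B)^2\le\max_B\nu(B)$, the right-hand side of \eqref{pairs-est} is at most
$$
2C_\eta+C\eta R\sum_{r\le R}\Bigl({r\over R}\Bigr)^{\delta/4}\le 2C_\eta+C\eta R .
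$$

To estimate the left-hand side, fix a negative power $\e$ of $2$ such that $2^{d+1}A\e^{d-2+\delta/2}\le1/2$, and let $R\ge1/\e$. For each $x$ the set $\{y:|y-x|<\e R/2\}$ meets at most $2^d$ cubes of $\DD_{\e R}$, so that its $\nu$-measure is at most $1/2$ by \eqref{frostman}. We conclude that
$$
{\e R\over 8e}\le2C_\eta+C\eta R .
$$
This is false if we choose first $\eta$ small and then $R$ large.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{t-div}}]
Assume \eqref{bounded} and set $\delta=1/12$. Let $R$ be a large scale and let $Q=[-4R,4R)^d\cap\ZZ^d$. We consider pairs $(x,y)$ with $x\in\Lambda_R$ and $R/2<|y-x|\le R$, and treat two notions of {\em link} at the same time:
\begin{itemize}
\item[(a)] the pair is a link if $x\lr y$. In this case we set $V(x)=\CC(x)\cap Q$;
\item[(b)] the pair is a link if $x\lr y$ within $x+\Lambda_R$. In this case $V(x)$ is the set of points connected to $x$ within $Q$.
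\end{itemize}
Let $w$ be the indicator function of the set of links, and let $g=\EE\sum_yw(0,y)$. Summing \eqref{critical} over $R/2<n\le R$, we have in both cases
\begin{equation}\label{g-below}
g\ge {R\over4d}.
\end{equation}
We claim that in both cases, for $R$ large enough,
\begin{equation}\label{g-above}
R^{d+2}g^2\le CR^{2\delta}(1+Z),\qquad\hbox{where }Z=\EE\sum_{x\in Q}\rho(x)\,\#V(x).
\end{equation}

Translation invariance gives
$$
\EE\sum_{x,y}w(x,y)|x-y|\ge cR^{d+1}g,\qquad \EE\rho(x)\le2g .
$$
If $x'\notin V(x)$ then a link with an end at $x$ and a link with an end at $x'$ are realized by disjoint paths. By the BK inequality,
$$
\EE[\rho(x)\rho(x');\ x'\notin V(x)]\le4g^2 .
$$
If $x'\in V(x)$ then $\rho(x')\le2\#V(x)$, and a cube $B$ contains at most $K(B)$ such points $x'$. By Proposition \ref{volume} and \eqref{tight} with $\alpha=R^{\delta/2}$, outside an event of probability at most $CR^d\exp(-R^{\delta/2}/9)$ we have
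\begin{equation}\label{good}
K(B)\le Cr^{d-2}R^\delta\qquad\hbox{for all }r\le8R\hbox{ and }B\in\DD_r .
\end{equation}
All the random variables involved are bounded by a fixed power of $R$, so that the exceptional event contributes at most a constant to their expectations. Hence
$$
r^{2-d}\,\EE\sum_{B\in\DD_r}\rho(B)^2\le C\bigl(R^dr^2g^2+R^\delta Z+1\bigr).
$$
Proposition \ref{pairs} now gives
$$
cR^{d+1}g\le CC_\eta R^dg+C\eta R^{d+1}g+C\eta R^{d/2}(\log R)(R^\delta Z+1)^{1/2}.
$$
If $\eta$ is small and $R$ is large then the first two terms on the right are absorbed by the left-hand side, and \eqref{g-above} follows.

We first use \eqref{g-above} in case (a). By \eqref{good} with $B=Q$,
$$
Z\le\EE[\rho(Q)K(Q)]\le CR^{2d-2+\delta}g+C .
$$
Together with \eqref{g-below} and \eqref{g-above} this gives
$$
\sum_{R/2<|y|\le R}\tau(y)=g\le CR^{d-4+3\delta}\le CR^{1+3\delta},
$$
where we have used that $d\le5$. Summing over scales, we obtain $T(R)\le CR^{1+3\delta}$ for all $R$.

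We then use \eqref{g-above} in case (b). By \eqref{tree} with $A=Q$,
$$
Z\le2\sum_{x\in Q}\EE\bigl[(\#V(x))^2\bigr]\le CR^d\,T(8R)^3\le CR^{d+3+9\delta}.
$$
Therefore $g^2\le CR^{1+11\delta}=CR^{23/12}$. For large $R$ this contradicts \eqref{g-below}.
\end{proof}

\begin{remark}[plaquette percolation]\rm
The dual form of \eqref{cell} (see \cite{JKO}) expresses $1/\sigma(p,h)$ as the infimum of $\EE\sum_iJ_i^2/a_i$ over the stationary divergence-free fields $J\in L^2$ with mean $e_1$. Taking the infimum in $h$ we get
$$
{1\over\sigma(p)}=\inf_J\sum_i\EE\bigl[J_i^2;\ U_{\{0,e_i\}}>p\bigr].
$$
For $d=3$ the plaquettes dual to the closed edges form the plaquette percolation model of \cite{ACCFR}, with density $1-p$. The right-hand side is then the cell formula for a lattice Maxwell energy carried by those plaquettes. By Theorem \ref{t-div} its effective coefficient is positive exactly when the density exceeds $1-p_c$, and it tends to zero at that threshold.
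\end{remark}

\section{The logarithmic law}\label{sec-log}
We now turn to high dimension, where the rate of divergence can be determined. We use the convention $1/0=+\infty$.

\begin{theorem}[logarithmic law]\label{t-log}
Let $d\ge11$ or, more generally, let \eqref{two-point} hold. Then for all $p\le p_c$ and $1\le h\le+\infty$ we have
$$
c\log L\le\sigma(p,h)\le C\log L,\qquad\hbox{where } L=2+\min\Bigl\{h,{1\over p_c-p}\Bigr\}.
$$
In particular $\sigma(p)$ is of order $\log(1/(p_c-p))$ as $p\uparrow p_c$, and $\sigma(p_c,h)$ is of order $\log h$ as $h\to+\infty$.
\end{theorem}

It suffices to consider finite $h$. The two inequalities are proved in Propositions \ref{lbound} and \ref{ubound}. Throughout the section we assume \eqref{two-point}, and for a random variable $q$ we write
$$
S_rq=r^{-d}\sum_{x\in Q_r}q(x),\qquad \|q\|_*^2=\sum_{r}r^2\,\EE\bigl[(S_rq)^2\bigr],
$$
the last sum being over all scales.

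\begin{proposition}[lower bound]\label{lbound}
We have $\sigma(p,h)\ge c\log L$.
\end{proposition}

\begin{proof}
We give the argument here, and prove the three claims that it uses afterwards.

Let $\e>0$ be a small constant and $A$ a large one. We call $(x,y)$ an {\em $R$-link} if
$$
y_1-x_1\ge\e R\qquad\hbox{and}\qquad x\lr y\hbox{ within }x+\Lambda_R .
$$
Such a link is {\em retained} if at most $AR^4$ points are connected to $x$ within $x+\Lambda_{3R}$. We set $w_R(x,y)=R^{-3}$ on retained $R$-links and $w_R(x,y)=0$ otherwise. The corresponding charge, total weight and mean dipole moment are
$$
q_R=\sum_y\bigl(w_R(y,0)-w_R(0,y)\bigr),\quad
\rho_R=\sum_y\bigl(w_R(y,0)+w_R(0,y)\bigr),\quad
m_R=\EE\sum_yw_R(0,y)\,y_1 .
$$
Note that $|q_R|\le\rho_R$, and that $\EE q_R=0$ by translation invariance.

\medskip\noindent
{\bf Claim 1.} The constants $\e$, $A$ and a scale $R_0$ can be chosen so that
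\begin{equation}\label{basic}
m_R\ge c,\qquad \rho_R\le CR,\qquad \EE\rho_R\le {C\over R}\qquad\hbox{for all }R\ge R_0 .
\end{equation}
This is proved in Proposition \ref{dipoles}.

\medskip\noindent
{\bf Claim 2.} If $\RR$ is a set of $n$ scales $R\ge R_0$ and $q=\sum_{R\in\RR}q_R$, then $\|q\|_*^2\le Cn$.
This is proved in Proposition \ref{orth}.

\medskip\noindent
{\bf Claim 3.} If $u,q\in L^2(\PP)$ and $\EE q=0$, then $|\EE[uq]|^2\le C\|q\|_*^2\,\EE\sum_i(D_iu)^2$.
This is proved in Proposition \ref{dual}.

\medskip
Let $t=h^{-1}+p_c-p$ and $N=t^{-1/(2d+2)}$. Let $\RR$ be the set of scales in $[R_0,N]$, and let $n=\#\RR$. Since $\sigma\ge1$ by \eqref{coercive}, we may suppose that $L$ is large. Then $n\ge c\log L$, because $t\le 2/(L-2)$. We set $w=\sum_{R\in\RR}w_R$ and $q=\sum_{R\in\RR}q_R$.

Let $u\in L^2(\PP)$ and $\varphi(x)=x_1+u(x)$. By translation invariance,
$\EE\sum_yw(0,y)u(y)=\EE\sum_yw(y,0)u$, so that
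\begin{equation}\label{identity}
\sum_{R\in\RR}m_R=\EE\sum_yw(0,y)\bigl(\varphi(y)-\varphi(0)\bigr)-\EE[uq].
\end{equation}
If $w(0,y)>0$ then $0$ and $y$ are joined by a $p_c$-open path in $\Lambda_N$. For each edge $e=\{z,z'\}$ we have
$$
\EE\bigl[|\varphi(z)-\varphi(z')|;\ U_e\le p_c\bigr]\le\EE\bigl[a_e^{-1};\ U_e\le p_c\bigr]^{1/2}F_{p,h}(u)^{1/2}\le t^{1/2}F_{p,h}(u)^{1/2}.
$$
Moreover $\sum_yw(0,y)\le CN$ by \eqref{basic}. Summing over the edges of $\Lambda_N$, we see that the first term on the right-hand side of \eqref{identity} is at most
$$
CN^{d+1}t^{1/2}F_{p,h}(u)^{1/2}=CF_{p,h}(u)^{1/2}.
$$
By Claims 2 and 3 and by \eqref{coercive}, we have $|\EE[uq]|\le C\sqrt n\,F_{p,h}(u)^{1/2}$. The left-hand side of \eqref{identity} is at least $cn$ by Claim 1. Hence $F_{p,h}(u)\ge cn$, and the proposition follows since $u$ is arbitrary.
\end{proof}

\begin{proposition}[dipoles of a given length]\label{dipoles}
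There exist $\e$, $A$ and $R_0$ such that \eqref{basic} holds. Moreover, for all $R\ge R_0$ and all scales $r$,
\begin{equation}\label{profile}
r\,\|S_rq_R\|_{L^2}\le C\Bigl(\min\Bigl\{{r\over R},{R\over r}\Bigr\}+r^{-1/2}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $\e<1/2$ and $\ell=\e R\ge1$. Let $Y$ be the number of points $y\in\CC(0)\cap\Lambda_{2\ell}$ with $y_1\ge\ell$. Then $\EE Y\ge c\ell^2$ by \eqref{two-point}, while \eqref{arm} and \eqref{second} give
$$
\EE[Y;\Delta\ge R]\le C\ell^3R^{-1}=C\e\ell^2 .
$$
If $\Delta<R$ then each point counted by $Y$ gives an $R$-link $(0,y)$. We fix $\e$ small and $R_0\ge1/\e$, so that the expected number of $R$-links starting at $0$ is at least $cR^2$. If $X=\#(\CC(0)\cap\Lambda_{3R})$, the expected number of those that are not retained is at most
$$
\EE[X;X>AR^4]\le{\EE X^2\over AR^4}\le {C\over A}R^2 .
$$
Fixing $A$ large we obtain $m_R\ge c$.

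At most $AR^4$ retained links start at a given point. Suppose now that $(x,y)$ is retained and that $(x',y)$ is an $R$-link. Then $x'$ is connected to $y$ within $x'+\Lambda_R\subset x+\Lambda_{3R}$, and hence to $x$ within $x+\Lambda_{3R}$. It follows that at most $AR^4$ retained links end at a given point, so that $\rho_R\le2AR$. Finally, the expected number of $R$-links with an end at a given point is at most $2T(R)\le CR^2$. This completes the proof of \eqref{basic}.

We now prove \eqref{profile} for $r\le R$. Let $x,x'\in Q_r$. Bounding retained links by all $R$-links and using the BK inequality, we get
$$
\EE\bigl[\rho_R(x)\rho_R(x');\ x'\notin\CC(x)\bigr]\le CR^{-2}.
$$
On the event $x\lr x'$ we use $\rho_R(x')\le CR$ and $\rho_R(x)\le R^{-3}\#(\CC(x)\cap\Lambda_{2R})$. By \eqref{tree},
$$
\EE\bigl[\rho_R(x)\rho_R(x');\ x\lr x'\bigr]\le CR^{-2}\sum_z\tau(x-z)\tau(x'-z)\,t_{2R}(z)\le C\sum_z\tau(x-z)\tau(x'-z).
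$$
Summing over $x$ and $x'$ and using \eqref{conv} we obtain
\begin{equation}\label{rho-cube}
\EE\bigl[\rho_R(Q_r)^2\bigr]\le C\bigl(r^{2d}R^{-2}+r^{d+4}\bigr).
\end{equation}
Hence $r^2\,\EE[(S_rq_R)^2]\le C(r^2R^{-2}+r^{6-d})$, which implies \eqref{profile} since $d\ge7$.

If $r>R$ we partition $\ZZ^d$ into cubes $B$ of side $R$, and write
$$
\sum_{x\in Q_r}q_R(x)=\sum_BX_B,\qquad X_B=\sum_{x\in B}\sum_yw_R(x,y)\bigl({\bf 1}_{Q_r}(y)-{\bf 1}_{Q_r}(x)\bigr).
$$
The variable $X_B$ vanishes unless $B$ is within distance $R$ of both $Q_r$ and its complement, and there are at most $C(r/R)^{d-1}$ such cubes. It depends only on the edges within distance $3R$ of $B$, so that it is independent of $X_{B'}$ for all but a bounded number of cubes $B'$. Moreover $|X_B|\le\rho_R(B)$, and thus $\EE X_B^2\le CR^{2d-2}$ by \eqref{rho-cube}. Since $\sum_BX_B$ has mean zero, we get
$$
r^2\,\EE\bigl[(S_rq_R)^2\bigr]=r^{2-2d}\,{\rm Var}\Bigl(\sum_BX_B\Bigr)\le Cr^{2-2d}\Bigl({r\over R}\Bigr)^{d-1}R^{2d-2}=C\Bigl({R\over r}\Bigr)^{d-1},
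$$
which again implies \eqref{profile}.
\end{proof}

The term $r^{-1/2}$ in \eqref{profile} does not decay with $R$, so that the triangle inequality alone would only give $\|q\|_*\le Cn$. To do better we use that charges of very different lengths have a small overlap.

\begin{proposition}[almost orthogonality]\label{orth}
Let $\RR$ be a set of $n\ge1$ scales $R\ge R_0$. Then $\|\sum_{R\in\RR}q_R\|_*^2\le Cn$.
\end{proposition}

\begin{proof}
Fix $r=2^j$ and set $b_r=\sum_{R\in\RR}\min\{r/R,R/r\}$. Then $b_r\le3$ and $\sum_rb_r\le3n$. By \eqref{profile} and the triangle inequality,
\begin{equation}\label{short}
r^2\Bigl\|\sum_{R\in\RR,\ R\le r^2}S_rq_R\Bigr\|_{L^2}^2\le Cb_r+C(1+j)^22^{-j}.
\end{equation}

Let now $R,R'\in\RR$ with $r^2<R\le R'$. By \eqref{profile} and the Cauchy--Schwarz inequality,
$$
r^2\bigl|\EE[S_rq_R\,S_rq_{R'}]\bigr|\le {C\over r}.
$$
On the other hand, by \eqref{basic},
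$$
r^2\bigl|\EE[S_rq_R\,S_rq_{R'}]\bigr|\le r^2\|q_R\|_{L^\infty}\|q_{R'}\|_{L^1}\le Cr^2{R\over R'}.
$$
For fixed $R$ we use the first estimate for the at most $3j+1$ scales $R'\le r^3R$, and the second one for the others. The sum over $R'$ is then at most $C(1+j)2^{-j}$, and hence
\begin{equation}\label{long}
r^2\Bigl\|\sum_{R\in\RR,\ R>r^2}S_rq_R\Bigr\|_{L^2}^2\le Cn(1+j)2^{-j}.
\end{equation}
The conclusion follows by summing \eqref{short} and \eqref{long} over $j\ge0$.
\end{proof}

\begin{proposition}[duality estimate]\label{dual}
If $u,q\in L^2(\PP)$ and $\EE q=0$ then
$$
|\EE[uq]|^2\le C\|q\|_*^2\,\EE\sum_i(D_iu)^2 .
$$
\end{proposition}

\begin{proof}
Translations act on $L^2(\PP)$ as a unitary representation of $\ZZ^d$. Let $\mu_u$ and $\mu_q$ be the spectral measures of $u$ and $q$ on $[-\pi,\pi)^d$. By ergodicity, $\mu_q(\{0\})=(\EE q)^2=0$. Setting $\omega(\theta)=4\sum_i\sin^2(\theta_i/2)$, the spectral theorem and the Cauchy--Schwarz inequality give
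$$
|\EE[uq]|^2\le\int\omega\,d\mu_u\int{1\over\omega}\,d\mu_q,\qquad \int\omega\,d\mu_u=\EE\sum_i(D_iu)^2 .
$$
Moreover
$$
\EE\bigl[(S_rq)^2\bigr]=\int s_r^2\,d\mu_q,\qquad\hbox{where } s_r(\theta)=\prod_{i=1}^d{\sin(r\theta_i/2)\over r\sin(\theta_i/2)}.
$$
Given $\theta\ne0$, let $r$ be the scale such that $\pi/2<r|\theta|\le\pi$. Then $s_r(\theta)\ge(2/\pi)^d$ and $\omega(\theta)\ge4|\theta|^2/\pi^2\ge r^{-2}$. Hence $1/\omega\le C\sum_rr^2s_r^2$ away from the origin, and it remains to integrate with respect to $\mu_q$.
\end{proof}

\begin{proposition}[upper bound]\label{ubound}
We have $\sigma(p,h)\le C\log L$.
\end{proposition}

\begin{proof}
By monotonicity \eqref{arm} holds for all $p\le p_c$, so that
$$
\EE_p[\Delta^2;\Delta\le\ell]\le C\log\ell\qquad\hbox{for }\ell\ge2 .
$$
Lemma \ref{test} with $\ell=1+\sqrt h$ then gives $\sigma(p,h)\le C\log(2+h)$.

If $p<p_c$ we also use $\Delta\le\#\CC(0)$, \eqref{third} and \eqref{suscept} to obtain
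$$
\EE_p[\Delta^2;\Delta>\ell]\le{1\over\ell}\,\EE_p\bigl[(\#\CC(0))^3\bigr]\le{C\over\ell\,(p_c-p)^5}.
$$
With the choice $\ell=2(p_c-p)^{-5}$, estimate \eqref{bary} gives
$$
\sigma(p,h)\le\sigma(p)\le C\log\Bigl(2+{1\over p_c-p}\Bigr).
$$
The smaller of the two bounds is $C\log L$, as required.
\end{proof}

\end{document}
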